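\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bs}{\backslash}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Lef}{\mathrm{Lef}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
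\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Poles of Eisenstein series and descent for arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The descent of Ginzburg--Rallis--Soudry and of Hundley--Sayag starts from a
pole of an Eisenstein series induced from a general linear group. We show that
a pole forces descent, in the sense of weak functoriality, for every maximal
parabolic subgroup of every semisimple group over a number field: the inducing
cuspidal representation is CAP or arises by way of twisted endoscopy. Neither
genericity nor multiplicity one is assumed. As applications we obtain descent
from $GE_7$ to quasisplit groups of type $E_6$, and from split and nonsplit
groups of type $E_6$ to $F_4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a number field with adele ring $\A$. According to Langlands, an
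automorphic representation of a reductive $F$-group should be governed by a
homomorphism into the $L$-group. When the image of this homomorphism lies in a
smaller $L$-group, the representation should come from a smaller group.
The problem of \emph{descent} is to recognize this situation by analytic means,
and then to prove that the representation of the smaller group exists.

\subsection{Functoriality and poles}

The expected test is a pole. If $\tau$ is a tempered cuspidal representation of
$M(\A)$ and $r$ is a representation of ${}^LM$, then $L^S(s,\tau,r)$ should
have a pole at $s=1$ exactly when the parameter of $\tau$ fixes a nonzero
vector in $r$. A large supply of $L$-functions for which the question makes
sense was found by Langlands \cite{La71}. They occur in the constant terms of
Eisenstein series on a group $G$ having $M$ as a maximal Levi subgroup. In the
local theory, Shahidi has related the poles of the corresponding intertwining
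operators to twisted endoscopy \cite{Sh92,Sh00}.

\subsection{The descent method}

For self-dual representations of general linear groups, Ginzburg, Rallis and
Soudry \cite{GRS} produce a representation of a classical group from a Fourier
coefficient of the residue of such an Eisenstein series. Hundley and Sayag
\cite{HS} carried this out for essentially self-dual representations and
$GSpin$ groups. Together with \cite{AS}, their theorem describes the image of
the generic transfer from these groups.

A few cases involving $G_2$ have been settled since. Hundley and Liu \cite{HL}
studied descent from $GL_7$, and their work has been extended by Gan and Lapid
(see the introduction to \cite{GST}). Gan and Savin \cite{GS} treated descent
from $PGSp_6$ by means of an exceptional theta correspondence. Each of these
arguments depends on a construction special to the groups at hand.

\subsection{Beyond classical groups}

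The natural tool for a general group is the twisted trace formula. Its
stabilization by M{\oe}glin and Waldspurger \cite{MW16} has become
unconditional through the work of Halleck-Dub\'e \cite{HD}. Gan, Shin and
Takanashi \cite{GST} have recently used it to \emph{lift} representations from
the endoscopic groups attached to triality.

For descent there is an obstacle. Suppose that $\tau$ is isomorphic to its
twist by an automorphism $\theta$ of $M$. The coefficient of $\tau$ in the
twisted trace formula is the trace of $\theta$ on the space of embeddings of
$\tau$ into the cusp forms. This trace can be zero, and then the formula does
not see $\tau$. That happens for the representations of $SO_{2n}$ which occur
with multiplicity two \cite{Ar13}. For $GL_n$ the difficulty is absent because
of multiplicity one, but for groups such as $E_6$ and $E_7$ no comparable
control of multiplicities is available.

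\subsection{Descent for an arbitrary maximal Levi subgroup}

We show that a pole removes this obstacle. In the following statement,
cuspidal representations are unitary and trivial on the split component of the
center, and Eisenstein series are normalized so that $\Re s=0$ is the unitary
axis. Weak lifts and CAP representations are defined in section
\ref{s:notions}.

\begin{theorem*}[MAIN THEOREM]
Let $G$ be a connected semisimple $F$-group, $P=MN$ a maximal parabolic
$F$-subgroup, and $\tau$ a cuspidal representation of $M(\A)$. Suppose that
some Eisenstein series induced from $\tau$ has a pole in $\Re s>0$. Let
$\theta$ be the automorphism of $M$ given by an element of $G(F)$ which
normalizes $M$ and carries $P$ to the opposite parabolic. (The pole guarantees
that there is such an element.) Then:
\begin{enumerate}
\item $\theta$ acts by a scalar on the multiplicity space of $\tau$.
Equivalently, every irreducible space of cusp forms isomorphic to $\tau$ is
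stable under $\theta$.
\item Either $\tau$ is CAP, or there is an elliptic twisted endoscopic group
$H$ of $(M,\theta)$ such that $\tau$ is a weak lift of an automorphic
representation of $H$, or of an iterated endoscopic group of $H$.
\end{enumerate}
\end{theorem*}

The group need not be quasisplit, $\tau$ need not be generic, and there is no
condition at any place.

\subsection{Applications}

We apply the theorem to the standard $L$-functions of $E_7$ and $E_6$. For
generic representations, Ginzburg \cite{Gi} gave integral representations of
both. The stabilizer of a general vector has identity component $E_6(\C)$ in
the first case and $F_4(\C)$ in the second.

A group is \emph{of classical type} if all components of its root system are
of type $A$, $B$, $C$ or $D$. We say that $\tau$ is \emph{of classical origin}
if it is a weak lift from a group of classical type which is reached from
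$(M,\theta)$ by endoscopy and passage to Levi subgroups. See Definition
\ref{d:chain}.

Let $GE_7$ be the Levi subgroup of type $E_7$ in the split group $E_8$. Its
center is $\G_m$. Denote its similitude character by $\nu$, and the
$56$-dimensional standard representation of its dual group by $r_{56}$.

\begin{thm}\label{t:E7}
Let $\tau$ be a cuspidal representation of $GE_7(\A)$ with central character
$\omega$. Suppose that $L^S(s,\tau,r_{56})$ has a pole at $s=1$.
\begin{enumerate}
\item We have $\omega^2=1$, and every irreducible space of cusp forms
isomorphic to $\tau$ is stable under multiplication by $\omega\circ\nu$.
\item Suppose that $\omega\ne1$, and let $E/F$ be the associated quadratic
extension. If $\tau$ is neither CAP nor of classical origin, then it is a weak
lift of a cuspidal representation of a quasisplit group of type ${}^2E_6$
whose adjoint group splits over $E$.
\end{enumerate}
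\end{thm}

Next let $J$ be an Albert algebra over $F$, and let $L_J$ be the group of
similitudes of its cubic norm, modulo scalars. This is an adjoint group of
inner type $E_6$, either split or of $F$-rank two. In the second case it has no
generic representations. Let $r_{27}$ be one of the two $27$-dimensional
irreducible representations of its dual group.

\begin{thm}\label{t:E6}
Let $\tau$ be a cuspidal representation of $L_J(\A)$ such that
$L^S(s,\tau,r_{27})$ has a pole at $s=1$. Assume one of the following:
\begin{itemize}
\item[(a)] $\tau$ is neither CAP nor of classical origin;
\item[(b)] $\tau_v$ is the Steinberg representation at some finite place $v$.
\end{itemize}
Then $\tau$ is a weak lift of a cuspidal representation $\sigma$ of the split
group $F_4$. In case {\rm(b)} one can take $\sigma_v$ to be the Steinberg
representation.
\end{thm}

In case (a) we also obtain a character identity, \eqref{e:identity}, which
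relates the cuspidal multiplicities on $L_J$ to those on $F_4$.

\begin{rmk}
These results have limits. Unlike \cite{GRS,HS}, they do not realize the
descent as an explicit space of functions, and we do not prove that a lift
necessarily has a pole. Outside case (b), a representation of classical origin
is not shown to come from ${}^2E_6$ or $F_4$ as well. Finally, if $\theta$ is
inner on the derived group of $M$, one of the groups $H$ in the Main Theorem
can have the same root system as $M$. This is why Theorem \ref{t:E7} asserts no
descent when $\omega=1$.
\end{rmk}

\subsection{The structure of the argument}

There are four steps.
\begin{enumerate}
\item We induce from the whole $\tau$-isotypic space of cusp forms. The global
intertwining operator then factors as $U\otimes B(s)$, where $U$ is the unitary
operator by which $\theta$ acts on the multiplicity space.
\item By the Maass--Selberg relation, the residue of this operator is positive
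semidefinite. This forces $U$ to be a scalar.
\item Hence $\tau$ occurs in the twisted trace formula with its full
multiplicity. The stabilization yields a representation of an endoscopic
group.
\item For $E_7$ and $E_6$ we determine which endoscopic groups can occur.
\end{enumerate}
The positivity of the residue goes back to Langlands \cite{La76}. Lapid and
Rallis \cite{LR} used it to prove the nonnegativity of central $L$-values. What
we add is its effect on the multiplicity space. The use of Lefschetz functions
at a Steinberg place follows \cite{Ko,BLS,CC}.

\subsection{Structure of the paper}

Part 1 fixes notation and states what we need from the trace formula. Part 2
proves the Main Theorem. Part 3 contains the proofs of Theorems \ref{t:E7} and
\ref{t:E6}, which can be read independently. One local computation is left to
an appendix.

\part{General matters}

\section{Notation and notions related to functoriality}\label{s:notions}

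\subsection{Cusp forms}

Let $L$ be a connected reductive $F$-group, with $L$-group
${}^LL=\wh L\rtimes W_F$. Let $A_L^+$ be the identity component of the group of
real points of the maximal $\Q$-split central torus of
$\operatorname{Res}_{F/\Q}L$. Put $[L]=A_L^+L(F)\bs L(\A)$.

A cuspidal representation of $L(\A)$ is an irreducible unitary representation
$(\tau,V_\tau)$ for which the \emph{multiplicity space}
$$\cM(\tau)=\Hom_{L(\A)}\bigl(V_\tau,L^2_\cusp([L])\bigr)$$
is nonzero. This is a Hilbert space of finite dimension $m(\tau)$. We identify
the $\tau$-isotypic subspace $L^2_\tau\subset L^2_\cusp([L])$ with
$\cM(\tau)\otimes V_\tau$. (On the auxiliary groups of endoscopy we allow any
unitary central character.)

The letter $S$ denotes a finite set of places, containing the infinite ones,
outside of which all data are unramified. For $v\notin S$ we write $c_v(\tau)$
for the Satake class of $\tau_v$, and we put
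$c^S(\tau)=(c_v(\tau))_{v\notin S}$.

\subsection{The action of an automorphism}

Let $\theta$ be an $F$-automorphism of $L$ whose square is conjugation by an
element of $L(F)$. Let $R$ denote right translation on $L^2([L])$, and put
$$(R_\theta\varphi)(x)=\varphi(\theta^{-1}(x)).$$
The operator $R_\theta$ is unitary, it preserves cuspidality, and
$R_\theta R(x)=R(\theta(x))R_\theta$.

Suppose that $\tau\circ\theta\cong\tau$. Choose a unitary operator $A$ on
$V_\tau$ with $A\tau(x)=\tau(\theta(x))A$. Then $R_\theta$ preserves
$L^2_\tau$, and $R_\theta(1\otimes A^{-1})$ commutes with $L(\A)$. By Schur's
lemma,
\begin{equation}\label{e:UA}
R_\theta|_{L^2_\tau}=U\otimes A
\end{equation}
for a unitary operator $U$ on $\cM(\tau)$.

\begin{defn}
We call $\tau$ \emph{$\theta$-scalar} if $\tau\circ\theta\cong\tau$ and $U$ is
a scalar. We then write $A_\tau$ for the unique choice of $A$ with $U=1$.
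\end{defn}

The irreducible closed subspaces of $L^2_\tau$ are the spaces
$\ell\otimes V_\tau$, with $\ell$ a line in $\cM(\tau)$. So $\tau$ is
$\theta$-scalar if and only if all of them are stable under $R_\theta$.

\subsection{Weak lifts}

An endoscopic datum need not provide a homomorphism defined on a whole
$L$-group, so we use a slightly more flexible notion.

\begin{defn}
A \emph{lifting datum} for $L$ is a triple $(H,\cH,\xi)$ as follows:
\begin{itemize}
\item $H$ is a connected reductive $F$-group;
\item $\cH\subset{}^LH$ is a closed subgroup which contains $\wh H_\der$ and
maps onto $W_F$;
\item $\xi:\cH\to{}^LL$ is a continuous homomorphism over $W_F$, algebraic on
$\cH\cap\wh H$.
\end{itemize}
A family $c'$ of Satake classes for $H$ \emph{lifts} to a family $c$ for $L$
if, for almost all $v$, the class $c'_v$ contains an element $h\in\cH$ with
$\xi(h)\in c_v$. We say that $\tau$ is a \emph{weak lift} of an automorphic
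representation $\sigma$ of $H(\A)$ if $c^S(\sigma)$ lifts to $c^S(\tau)$.
\end{defn}

When $\cH={}^LH$ this is the usual notion. A Levi subgroup of $L$ gives a
lifting datum. A cuspidal representation is \emph{CAP} if it is a weak lift of
an automorphic representation of a proper Levi subgroup. An endoscopic datum,
twisted or not, also gives a lifting datum, in which $H$ is a $z$-extension of
the endoscopic group \cite[\S2.2]{KS}. We call this $H$ an endoscopic group
too. It has the same root system and the same adjoint group.

\begin{lem}\label{l:compose}
Let $(H,\cH,\xi)$ be a lifting datum for $L$. Let $(H',\cH',\xi')$ be the datum
for $H$ given by a Levi subgroup or an ordinary endoscopic group. Then
$(H',\xi'^{-1}(\cH),\xi\xi')$ is a lifting datum for $L$. If $c''$ lifts to
$c'$ and $c'$ lifts to $c$, then $c''$ lifts to $c$.
\end{lem}

\begin{proof}
Let $Z$ be the connected center of $\wh H$. It lies in $\xi'(\cH')$, and
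${}^LH=Z\cH$. Hence $\xi'^{-1}(\cH)$ maps onto $W_F$. It contains $\wh H'_\der$
because $\xi'(\wh H'_\der)\subset\wh H_\der$.

Now suppose that $h'\in\cH'$ and $h\in\cH$, and that $\xi'(h')$ is conjugate to
$h$ under $\wh H=Z\wh H_\der$. After conjugating $h$ by an element of
$\wh H_\der$, and $h'$ by an element of $\xi'^{-1}(Z)$, we have $\xi'(h')=h$.
\end{proof}

\begin{defn}\label{d:chain}
A \emph{chain} for $(L,\theta)$ is a sequence $H_1,\dots,H_k$ with $k\ge1$, in
which $H_1$ is an elliptic endoscopic group of $(L,\theta)$, and $H_{i+1}$ is a
proper elliptic endoscopic group or a proper Levi subgroup of $H_i$. By Lemma
\ref{l:compose} it gives a lifting datum with group $H_k$. We say that $\tau$
is \emph{of classical origin} if it is a weak lift from the last group of some
chain, and that group is of classical type.
\end{defn}

\section{The stable twisted trace formula}

Let $(L,\theta)$ be as above, and assume that $\theta$ has no nontrivial fixed
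point on $A_L^+$. Let $\wt L=L\theta$ be the associated twisted space. We
regard a function $f$ on $\wt L(\A)$ as the function $x\mapsto f(x\theta)$ on
$L(\A)$.

Take $S$ sufficiently large in terms of $(L,\theta)$. Our test functions have
the form $f=f_S\otimes f^S$. Here $f_S$ is smooth, compactly supported and
finite under a maximal compact subgroup, and $f^S$ is the unit of the
unramified Hecke algebra.

Fix an infinitesimal character $\mu$ and a family $c=(c_v)_{v\notin S}$ of
Satake classes. Let $I^{\wt L}_{\mu,c}$ be the corresponding part of the
discrete part of the trace formula. Put
$$T^{\wt L}_{\mu,c}(f)=\sum_{\tau}\tr\bigl(R(f)R_\theta\,|\,L^2_\tau\bigr).$$
The sum is over the cuspidal $\tau\cong\tau\circ\theta$ which are unramified
outside $S$, have infinitesimal character $\mu$, and satisfy $c^S(\tau)=c$. It
is finite once the level and the archimedean types of $f$ are fixed. We use the
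same notation for a group without automorphism.

\begin{thm}\label{t:STF}
The following statements hold.
\begin{enumerate}
\item For a constant $\kappa_0>0$, the difference
$I^{\wt L}_{\mu,c}-\kappa_0T^{\wt L}_{\mu,c}$ is a linear combination of
twisted characters of irreducible representations with Satake classes $c$.
Each of them occurs in the residual spectrum, or is a summand of a
representation unitarily induced from the discrete spectrum of a proper Levi
subgroup.
\item There are constants $\iota(\wt L,H)>0$ such that
\begin{equation}\label{e:STF}
I^{\wt L}_{\mu,c}(f)=\sum_H\iota(\wt L,H)
\sum_{(\mu',c')\mapsto(\mu,c)}S^H_{\mu',c'}(f^H).
\end{equation}
Here $H$ runs over the relevant elliptic endoscopic data unramified outside
$S$, the function $f^H$ is a transfer of $f$, and the distributions
$S^H_{\mu',c'}$ are stable.
\item The same statements hold for each $H$ and its ordinary endoscopic
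groups. In the expansion \eqref{e:STF} of $I^H_{\mu',c'}$, the term for $H$
itself is $S^H_{\mu',c'}$, with coefficient $1$.
\end{enumerate}
\end{thm}

The first statement is the definition of the discrete part
\cite[Ch.~14]{LW}. The others are the stabilization
\cite[X.5 and X.8.1]{MW16}. The weighted fundamental lemmas assumed there are
proved in \cite{HD}; see also the introduction to \cite{GST}. On a
$z$-extension, functions and representations have a prescribed central
character. In general the endoscopic objects of \cite{MW16} are twisted spaces
with inner torsion. This does not affect the statements above, and it does not
occur in Part 3.

Every representation in (1) is automorphic, and is a weak lift from a proper
Levi subgroup \cite{La79}.

\begin{lem}\label{l:stable}
If $S^H_{\mu',c'}\ne0$, then $c'$ is the family of Satake classes of an
automorphic representation of $H$, or is the lift of such a family from an
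iterated proper elliptic endoscopic group of $H$.
\end{lem}

\begin{proof}
We use induction on the number of roots of $H$. If $I^H_{\mu',c'}\ne0$, then
$c'$ belongs to an automorphic representation of $H$, by Theorem
\ref{t:STF}(1). Otherwise Theorem \ref{t:STF}(3) shows that
$S^{H'}_{\mu'',c''}\ne0$ for a proper elliptic endoscopic group $H'$ and some
$c''$ lifting to $c'$. The group $H'$ has fewer roots than $H$.
\end{proof}

\part{The general case}

\section{Eisenstein series}

\subsection{Construction and standard properties}

Let $G$ and $P=MN$ be as in the Main Theorem, and let $\tau$ be a cuspidal
representation of $M(\A)$. Fix a maximal compact subgroup $K\subset G(\A)$ in
good position. Let $\delta$ be the modulus character of $P(\A)$. Let $h$ be a
positive multiple of $\log\delta$, extended to a right $K$-invariant function
on $G(\A)$.

Let $\cA(\tau)$ be the space of $K$-finite functions
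$\Phi:G(\A)\to L^2_\tau$ such that
$$\Phi(mng)=\delta^{1/2}(m)R(m)\Phi(g)\qquad(m\in M(\A),\ n\in N(\A)).$$
Its inner product is given by integration over $K$. Thus
$$\cA(\tau)=\cM(\tau)\otimes I(\tau),$$
where $I(\tau)$ is the analogous space of $V_\tau$-valued functions. Put
$\Phi_s=e^{sh}\Phi$ and $\varphi_s(g)=\Phi_s(g)(1)$. The Eisenstein series
induced from $\tau$ are the meromorphic continuations of the sums
$$E(g,\Phi,s)=\sum_{\gamma\in P(F)\bs G(F)}\varphi_s(\gamma g),
\qquad\Phi\in\cA(\tau).$$

Call $P$ \emph{self-associate} if some $w\in G(F)$ normalizes $M$ and carries
$P$ to its opposite. In that case put $\theta(m)=wmw^{-1}$. Then $w^2\in M(F)$,
and $\theta$ acts on $A_M^+$ by inversion. The integral
$$\int_{N(\A)}\varphi_s(w^{-1}ng)\,dn$$
defines the standard intertwining operator
$M(s):\cA(\tau)\to\cA(\tau\circ\theta^{-1})$. The constant term of
$E(\Phi,s)$ along $P$ is the sum of $\varphi_s$ and this integral. So every
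pole of $M(s)$ is a pole of an Eisenstein series.

\begin{thm}[Langlands; see {\cite[II.1.8 and IV.3.11]{MW95}}]\label{t:Langlands}
Suppose that some $E(\Phi,s)$ has a pole at a point $s_0$ with $\Re s_0>0$.
Then $P$ is self-associate, $\tau\circ\theta\cong\tau$, the point $s_0$ is
real, and $M(s)$ has a simple pole at $s_0$. Moreover $M(s)^*=M(\bar s)$.
\end{thm}

\subsection{The residue and the multiplicity space}

In this subsection we keep the hypothesis of Theorem \ref{t:Langlands}, and we
write $M_{-1}\ne0$ for the residue of $M(s)$ at $s_0$. The first lemma is
standard.

\begin{lem}\label{l:positive}
We have $\langle M_{-1}\Phi,\Phi\rangle\ge0$ for all $\Phi\in\cA(\tau)$.
\end{lem}

\begin{proof}
The number $b=\langle M_{-1}\Phi,\Phi\rangle$ is real, since $M(s)$ is
self-adjoint for real $s$. Take $s=s_0+it$ with $t$ real, small and nonzero.
For a large truncation parameter $T$, the Maass--Selberg relation
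\cite[\S4]{Ar80} says that $\|\Lambda^TE(\Phi,s)\|^2$ is a positive multiple of
$$\frac{e^{2s_0T}}{2s_0}\|\Phi\|^2-\frac{e^{-2s_0T}}{2s_0}\|M(s)\Phi\|^2
+\frac{e^{2itT}\langle\Phi,M(s)\Phi\rangle
-e^{-2itT}\langle M(s)\Phi,\Phi\rangle}{2it}.$$
We have $M(s)\Phi=(it)^{-1}M_{-1}\Phi+O(1)$. Multiplying by $t^2$ and letting
$t$ tend to $0$, we get
$$b-\frac{e^{-2s_0T}}{2s_0}\|M_{-1}\Phi\|^2\ge0.\qedhere$$
\end{proof}

\begin{lem}\label{l:factor}
Let $U$ and $A$ be as in \eqref{e:UA}. There is a meromorphic family of
operators $B(s)$ on $I(\tau)$ such that $M(s)=U\otimes B(s)$.
\end{lem}

\begin{proof}
Let $\Re s$ be large, so that the integrals below converge absolutely. Note
that $\delta\circ\theta=\delta^{-1}$ and $h\circ\theta=-h$ on $M(\A)$. For
$m\in M(\A)$ we therefore have
\begin{align*}
\int_{N(\A)}\varphi_s(w^{-1}nmg)\,dn
&=\delta(m)\int_{N(\A)}\varphi_s\bigl(\theta^{-1}(m)w^{-1}ng\bigr)\,dn\\
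&=\delta^{1/2}(m)e^{-sh(m)}
\int_{N(\A)}\Phi_s(w^{-1}ng)\bigl(\theta^{-1}(m)\bigr)\,dn.
\end{align*}
As an identity in $L^2_\tau$, this reads
$$(M(s)\Phi)_{-s}(g)=R_\theta\int_{N(\A)}\Phi_s(w^{-1}ng)\,dn.$$
Now take $\Phi=x\otimes\phi$ with $x\in\cM(\tau)$ and $\phi\in I(\tau)$. By
\eqref{e:UA} the right side equals
$$Ux\otimes A\int_{N(\A)}\phi_s(w^{-1}ng)\,dn.$$
The second factor does not depend on $x$, and it defines $B(s)\phi$. Since
$1\otimes B(s)=(U^{-1}\otimes1)M(s)$, both $B(s)$ and the identity continue
meromorphically.
\end{proof}

\begin{prop}\label{p:scalar}
The representation $\tau$ is $\theta$-scalar.
\end{prop}

\begin{proof}
By Lemma \ref{l:factor} we have $M_{-1}=U\otimes B_{-1}$, with $B_{-1}\ne0$.
By polarization there is $\phi\in I(\tau)$ for which
$\beta=\langle B_{-1}\phi,\phi\rangle$ is nonzero. Lemma \ref{l:positive},
applied to $x\otimes\phi$, gives
$$\langle\beta Ux,x\rangle\ge0\qquad\text{for all }x\in\cM(\tau).$$
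So the unitary operator $|\beta|^{-1}\beta U$ is positive semidefinite. Its
eigenvalues are nonnegative and of absolute value one. Hence it is the
identity.
\end{proof}

\begin{rmk}
As a check, take $G=PGL_{2n}$ and $\tau=\pi\boxtimes\pi$, with $\pi$ cuspidal
on $PGL_n$. The Rankin--Selberg $L$-function supplies a pole, and $U$
interchanges the factors of $\cM(\pi)\otimes\cM(\pi)$. So the proposition
gives the familiar equality $m(\pi)=1$.
\end{rmk}

\subsection{Poles of $L$-functions}

Assume now that $G$ is an inner form of a split group and that $P$ is
self-associate. Normalize $h$ to correspond to the fundamental weight attached
to $P$. Let $r_1,\dots,r_k$ be the graded pieces of the representation of
$\wh M$ on the Lie algebra of $\wh N$. The functions $L^S(s,\tau,r_i)$ are
given by absolutely convergent Euler products for $\Re s$ large, and they are
meromorphic on $\C$ \cite{La71}.

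Since $\tau$ is unitary,
$L^S(s,\tau,r_i^\vee)=\overline{L^S(\bar s,\tau,r_i)}$. So for zeros and poles
on the real axis it does not matter whether one uses the $r_i$ or their
contragredients.

\begin{lem}\label{l:Lpole}
Suppose that $L^S(s,\tau,r_1)$ has a pole at $s=1$. Suppose also that, for
$i\ge2$, the function $L^S(s,\tau,r_i)$ has neither zeros nor poles at real
$s\ge2$. Then $M(s)$ has a pole at a positive integer, and $\tau$ is
$\theta$-scalar.
\end{lem}

\begin{proof}
Let $s_0$ be the largest integer at which $L^S(s,\tau,r_1)$ has a pole. Then
$s_0\ge1$, and
$$C^S(s)=\prod_{i=1}^k\frac{L^S(is,\tau,r_i)}{L^S(1+is,\tau,r_i)}$$
has a pole at $s_0$. Fix an embedding of $\tau$ into the cusp forms, and
consider factorizable vectors $\otimes_v\phi_v$ which are spherical outside
$S$. By the formula of Gindikin and Karpelevich \cite{La71}, on such vectors
$M(s)$ is the product of $C^S(s)$ and the local intertwining operators $M_v(s)$
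for $v\in S$.

A local intertwining operator does not vanish at any point: there is a
$K_v$-finite $\phi_v$ such that $M_v(s)\phi_v$ either has a pole at $s_0$ or is
nonzero there. To see this, evaluate the integral at the identity on a smooth
section supported in the open cell. At an infinite place, use in addition the
continuity of the operator and the density of the $K_v$-finite vectors. See
\cite[IV.1]{Wa} and \cite[\S10.1]{Wal}.

With these choices the pole of $C^S(s)$ is not cancelled. Proposition
\ref{p:scalar} now applies.
\end{proof}

\section{Descent}

\subsection{Nonvanishing of the twisted trace}

Let $(L,\theta)$ be as in Theorem \ref{t:STF}, and let $\tau$ be a
$\theta$-scalar cuspidal representation of $L(\A)$. Enlarge $S$ as that theorem
requires. Put $c=c^S(\tau)$, and let $\mu$ be the infinitesimal character of
$\tau$.

\begin{lem}\label{l:nonzero}
We have $T^{\wt L}_{\mu,c}\ne0$. If $\tau$ is not CAP, then
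$I^{\wt L}_{\mu,c}=\kappa_0T^{\wt L}_{\mu,c}$.
\end{lem}

\begin{proof}
By \eqref{e:UA}, the term of $T^{\wt L}_{\mu,c}$ indexed by $\tau'$ is a
multiple of the twisted character of $\tau'$. The term indexed by $\tau$ is
$$m(\tau)\tr\bigl(\tau(f)A_\tau\bigr),$$
and $m(\tau)\ge1$. Distinct $\tau'$ in the sum agree outside $S$, so their
components $\tau'_S$ are inequivalent. The first assertion follows from the
linear independence of twisted characters.

If $\tau$ is not CAP, none of the representations described in Theorem
\ref{t:STF}(1) has Satake classes $c$. This gives the second assertion.
\end{proof}

\subsection{Proof of the Main Theorem}

The element $w$ exists by Theorem \ref{t:Langlands}, and part (1) is
Proposition \ref{p:scalar}. Suppose that $\tau$ is not CAP. Lemma
\ref{l:nonzero}, with $L=M$, shows that the left side of \eqref{e:STF} is a
nonzero distribution. Hence $S^H_{\mu',c'}\ne0$ for some elliptic endoscopic
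group $H$ of $(M,\theta)$ and some $c'$ lifting to $c$. Part (2) follows from
Lemmas \ref{l:stable} and \ref{l:compose}. \qed

\subsection{A refinement}

For the applications we need a more precise statement.

\begin{prop}\label{p:refined}
Let $\tau$ be $\theta$-scalar, and neither CAP nor of classical origin. Let
$\mathcal E$ be the set of those $H$ in \eqref{e:STF} which are not of
classical type and for which some family $c'$ lifts to $c$. Suppose that the
root system of each $H\in\mathcal E$ is $E_6$ or $F_4$. Then there are
constants $\kappa_H>0$ such that
$$T^{\wt L}_{\mu,c}(f)=\sum_{H\in\mathcal E}\kappa_H
\sum_{(\mu',c')\mapsto(\mu,c)}T^H_{\mu',c'}(f^H).$$
In particular, $\tau$ is a weak lift of a cuspidal representation of some
$H\in\mathcal E$.
\end{prop}

\begin{proof}
Endoscopic groups of a group of classical type are of classical type. So the
terms of \eqref{e:STF} with $H$ of classical type vanish, by Lemma
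\ref{l:stable} and the hypothesis on $\tau$.

Let $H\in\mathcal E$, and let $c'$ lift to $c$. Every proper closed subsystem
of $E_6$ or $F_4$ has only classical components. Hence all proper endoscopic
groups and all proper Levi subgroups of $H$ are of classical type. The
statement about endoscopic groups gives $S^H_{\mu',c'}=I^H_{\mu',c'}$, by
Theorem \ref{t:STF}(3) and Lemma \ref{l:stable}. The statement about Levi
subgroups shows that only the cuspidal spectrum contributes to
$I^H_{\mu',c'}$. Both assertions now follow from Lemma \ref{l:nonzero}.
\end{proof}

\part{Exceptional groups}

\section{Descent from $GE_7$}

\subsection{Notation}

Let $G$ be the split group of type $E_8$, and let $\alpha_0$ be its highest
root. Let $P=MN$ be the Heisenberg parabolic subgroup, so that $M=GE_7$. The
coroot $z=\alpha_0^\vee$ identifies $\G_m$ with the center of $M$. The root
$\alpha_0$ extends to the character $\nu$ of $M$, and $\nu(z(t))=t^2$.

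Let $w$ represent the reflection in $\alpha_0$, inside the copy of $SL_2$
attached to that root. It centralizes $M_\der$ and inverts the center.
Therefore
\begin{equation}\label{e:thetaE7}
\theta(m)=m\,z(\nu(m))^{-1}.
\end{equation}

Dually, $\nu$ gives an isomorphism $\hat z:\C^\times\to Z(\wh M)$, and $z$
gives a character $\lambda$ of $\wh M$ with $\lambda(\hat z(t))=t^2$. The
kernel of $\lambda$ is $\wh M_\der$, the simply connected group $E_7(\C)$. We
have
$$\hat\theta(g)=g\,\hat z(\lambda(g))^{-1},\qquad
\lambda(c_v(\tau))=\omega_v(\varpi_v),$$
where $\varpi_v$ is a uniformizer. The Lie algebra of $\wh N$ has two graded
pieces, $r_1=r_{56}$ and $r_2=\lambda$.

\subsection{Endoscopic groups}

\begin{lem}\label{l:E7endo}
Let $\tau$ be a cuspidal representation of $M(\A)$ with central character
$\omega\ne1$. Let $H$ be an endoscopic group of $(M,\theta)$, not of classical
type, such that some family of Satake classes for $H$ lifts to $c^S(\tau)$.
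Then $\omega$ is quadratic, $H$ is of type ${}^2E_6$, and the Galois group acts
on its Dynkin diagram through $\omega$.
\end{lem}

\begin{proof}
The endoscopic datum includes a semisimple element $x\hat\theta$ and a subgroup
$\cH\subset\wh M\times W_F$. We may multiply $x$ by a central element, so we
assume that $x\in E_7(\C)$. By definition $\cH$ commutes with $x\hat\theta$ up
to a locally trivial cocycle $W_F\to Z(\wh M)$. The Galois action on
$Z(\wh M)$ is trivial, so this cocycle is trivial. Thus every $(g,u)\in\cH$
satisfies
\begin{equation}\label{e:commute}
xgx^{-1}=g\,\hat z(\lambda(g)).
\end{equation}

Applying $\lambda$ gives $\lambda(g)^2=1$. The solutions of \eqref{e:commute}
with $\lambda(g)=1$ form the centralizer $C$ of $x$ in $E_7(\C)$, which is
connected by Steinberg's theorem \cite[Theorem 8.1]{St}. Hence $C$ is the dual
group of the endoscopic group, and $(g,u)\mapsto\lambda(g)$ factors through a
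character of $\cH/C=W_F$ of order at most two. By the hypothesis on $c^S(\tau)$
this character agrees with $\omega$ at almost all Frobenius elements. So it
equals $\omega$.

As $\omega\ne1$, there is $(g,u)\in\cH$ with $\lambda(g)=-1$. By
\eqref{e:commute}, $g$ does not commute with $x$. So $x$ is not central, and
the roots of $C$ form a proper closed subsystem of $E_7$. The only such
subsystems with a nonclassical component are the Levi subsystems of type $E_6$.
Thus $C$ is a Levi subgroup of that type.

The group $C$ has index two in its normalizer in $E_7(\C)$. The other coset
contains a representative of $-1\in W(E_7)$, which induces an outer
automorphism of $C_\der$. The element $g$ normalizes $C$, and it does not lie
in $C\cdot Z(\wh M)$ because it does not commute with $x$. So $g$ induces an
outer automorphism of $C_\der$. Elements with $\lambda(g)=1$ lie in $C$ and
induce inner automorphisms.
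\end{proof}

\subsection{Proof of Theorem \ref{t:E7}}

The function $L^S(s,\tau,r_2)=L^S(s,\omega)$ has neither zeros nor poles for
$s\ge2$. By Lemma \ref{l:Lpole}, $\tau$ is $\theta$-scalar. The central
character of $\tau\circ\theta$ is $\omega^{-1}$, so $\omega^2=1$. By
\eqref{e:thetaE7}, the operator $R_\theta$ acts on $L^2_\tau$ as multiplication
by $\omega\circ\nu$. This proves (1).

Under the hypotheses of (2), Lemma \ref{l:E7endo} shows that every
$H\in\mathcal E$ is of type ${}^2E_6$, with adjoint group split by $E$.
Proposition \ref{p:refined} completes the proof. \qed

\section{Descent from $E_6$}

\subsection{Notation}

Let $G$ be the adjoint group of type $E_7$ attached to $J$ by the
Tits--Kantor--Koecher construction. It has a self-associate maximal parabolic
subgroup $P=MN$ in which $N\cong J$ is abelian and $M$ is the group of
similitudes of the norm. Put $L=L_J=M/\G_m$. The automorphism $\theta$ of $M$
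induces an outer automorphism of $L$, which we denote by the same letter. An
Albert algebra over a $p$-adic field is split, so $L$ is split at every finite
place.

The dual group $\wh L$ is the simply connected group $E_6(\C)$, and it is the
derived group of $\wh M$. The Lie algebra of $\wh N$ has a single graded piece,
whose restriction to $\wh L$ is $r_{27}$ or its contragredient.

By Hilbert's Theorem 90 we have $L(F)=M(F)/F^\times$ and
$L(\A)=M(\A)/\A^\times$. So cuspidal representations of $L(\A)$ are the same as
cuspidal representations of $M(\A)$ with trivial central character, and the
multiplicity spaces agree. Lemma \ref{l:Lpole} therefore gives the following.

\begin{lem}\label{l:E6scalar}
If $\tau$ is a cuspidal representation of $L(\A)$ and $L^S(s,\tau,r_{27})$ has
a pole at $s=1$, then $\tau$ is $\theta$-scalar.
\end{lem}

\subsection{Endoscopic groups}

Consider an elliptic endoscopic datum of $(L,\theta)$, with semisimple element
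$x\hat\theta$. The Galois group acts trivially on $\wh L$, so as in Lemma
\ref{l:E7endo} the group $\cH$ commutes with $x\hat\theta$. The centralizer of
$x\hat\theta$ in $\wh L$ is connected \cite[Theorem 8.1]{St}. Hence
$\cH=\wh H\times W_F$, and $H$ is split and semisimple.

By Kac's classification \cite[Ch.~8]{Kac}, these data correspond to the five
nodes of the diagram $E_6^{(2)}$. The types of $\wh H$ are
$$F_4,\qquad C_4,\qquad B_3\times A_1,\qquad A_3\times A_1,\qquad
A_2\times A_2.$$
The first datum is the one with $x=1$. We call it \emph{principal}, and write
$H_0$ for its group, the split group $F_4$. Weak lifts from $H_0$ are taken
with respect to the inclusion $F_4(\C)=\wh L^{\hat\theta}\subset\wh L$.

\subsection{Proof of Theorem \ref{t:E6}, case (a)}

By Lemma \ref{l:E6scalar} and the list above, Proposition \ref{p:refined}
applies with $\mathcal E\subset\{H_0\}$. It provides the cuspidal
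representation $\sigma$. \qed

\medskip

Suppose in addition that the set $S$ for which $L^S(s,\tau,r_{27})$ has a pole
is large enough for Theorem \ref{t:STF}. Then Lemma \ref{l:E6scalar} applies to
every cuspidal $\tau'$ with $c^S(\tau')=c$. So the identity of Proposition
\ref{p:refined} becomes
\begin{equation}\label{e:identity}
\sum_{\tau'}m(\tau')\tr\bigl(\tau'(f)A_{\tau'}\bigr)
=\kappa_{H_0}\sum_\sigma m(\sigma)\tr\sigma(f^{H_0}).
\end{equation}
Here $\tau'$ runs over the cuspidal representations of $L(\A)$ with invariants
$(\mu,c)$, and $\sigma$ runs over the cuspidal representations of $H_0(\A)$
whose invariants map to $(\mu,c)$.

\subsection{Proof of Theorem \ref{t:E6}, case (b)}

Let $\tau_v=\St$, and keep the notation $(\mu,c)$. We take
$f=f_v^\Lef\otimes f^v$, where $f_v^\Lef$ is the Lefschetz function of section
\ref{s:appendix}. That section also describes the Euler--Poincar\'e function
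$f_v^\EP$ on $H_0(F_v)$. Among irreducible unitary representations, these
functions detect exactly the trivial representation $\mathbf 1$ and $\St$.

\medskip
\emph{Step 1: three standard facts.} The following hold for both $L$ and $H_0$.
Along a proper parabolic subgroup $Q$, the normalized Jacquet modules of
$\mathbf 1$ and $\St$ have central exponents $\delta_Q^{-1/2}$ and
$\delta_Q^{1/2}$ respectively.
\begin{itemize}
\item Neither $\mathbf 1$ nor $\St$ is a summand of a representation unitarily
induced from $Q$. Otherwise Frobenius reciprocity would give a unitary central
exponent.
\item An irreducible space of square integrable automorphic forms with
component $\St$ at $v$ is cuspidal. Indeed, a nonzero constant term would have
a positive exponent, contrary to \cite[I.4.11]{MW95}.
\item A discrete automorphic representation with a one-dimensional component at
a finite place is one-dimensional, by strong approximation.
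\end{itemize}
By the last fact, no finite component of $\tau$ is one-dimensional.

\medskip
\emph{Step 2: the twisted side.} By Step 1 and Theorem \ref{t:STF}(1),
$$I^{\wt L}_{\mu,c}(f)=\kappa_0T^{\wt L}_{\mu,c}(f),$$
and only representations $\tau'$ with $\tau'_v=\St$ contribute. These are
determined by their components away from $v$. The twisted trace of $f_v^\Lef$
on $\St$ is nonzero, and $\tau$ is $\theta$-scalar by Lemma \ref{l:E6scalar}.
As in Lemma \ref{l:nonzero}, we can therefore choose $f^v$ with
$I^{\wt L}_{\mu,c}(f)\ne0$.

\medskip
\emph{Step 3: the endoscopic side.} By Proposition \ref{p:transfer}, only $H_0$
contributes to \eqref{e:STF}, and we may take $f_v^{H_0}$ to be a multiple of
$f_v^\EP$. The transfers of $f_v^\EP$ to the proper endoscopic groups of $H_0$
vanish. So for some $(\mu',c')$ mapping to $(\mu,c)$ we have
$$I^{H_0}_{\mu',c'}(f^{H_0})=S^{H_0}_{\mu',c'}(f^{H_0})\ne0.$$
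By Step 1 there is a discrete automorphic representation $\sigma$ of $H_0(\A)$
with $c^S(\sigma)=c'$, and either $\sigma$ is trivial, or $\sigma$ is cuspidal
with $\sigma_v=\St$.

A principal $SL_2$ of $F_4(\C)$ is principal in $E_6(\C)$. So if $\sigma$ were
trivial, almost all components of $\tau$ would be trivial. Step 1 excludes
this. \qed

\section{Appendix: Local results on Lefschetz functions}\label{s:appendix}

In this section $F$ is a $p$-adic field, $L$ is the split adjoint group of type
$E_6$, and $\wt L$ is the nonidentity component of its automorphism group. Thus
$\wt L=L\theta$, where we may now take $\theta$ to preserve a pinning. As
before, $H_0$ is the split group $F_4$.

\subsection{The functions}

There is a function $f^\Lef\in C_c^\infty(\wt L(F))$ with the following
properties \cite[\S8]{BLS}, \cite[\S3.9]{Lab}.
\begin{itemize}
\item If $\pi$ is an admissible representation of $L(F)$, extended to
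$\wt L(F)$, then the twisted trace of $f^\Lef$ on $\pi$ is the alternating
trace of $\theta$ on $H^*(L(F),\pi)$.
\item Let $y\in\wt L(F)$ be strongly regular, with centralizer $T_y$ in $L$.
The orbital integral $O_y(f^\Lef)$ is $\vol(T_y(F))^{-1}$ if $T_y$ is
anisotropic, and it is zero otherwise.
\end{itemize}
Kottwitz's function $f^\EP$ on $H_0(F)$ has the same properties with $\theta=1$
\cite[\S2]{Ko}.

By a theorem of Casselman \cite[XI.3]{BW}, the only irreducible unitary
representations with nonzero cohomology are $\mathbf 1$ and $\St$. For each of
them the total cohomology has dimension one. So the two functions have nonzero
trace on these representations and on no other irreducible unitary ones.

\subsection{Their transfers}

\begin{prop}\label{p:transfer}
\begin{enumerate}
\item The function $f^\Lef$ transfers to zero on every nonprincipal endoscopic
group of $\wt L$. The function $f^\EP$ transfers to zero on every proper
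endoscopic group of $H_0$.
\item A nonzero multiple of $f^\EP$ is a transfer of $f^\Lef$ to $H_0$.
\end{enumerate}
\end{prop}

\begin{proof}
The centralizers of matching elements are isogenous. So it suffices to consider
elements with anisotropic centralizer.

The automorphism $\theta$ permutes a basis of the character lattice of a
maximal torus, both in $L$ and in its simply connected cover $L_\scn$. Hence
its fixed points on these tori are connected. It acts by inversion on the
center $\mu_3$ of $L_\scn$. It follows that $L_\scn\to L$ induces isomorphisms
on the $\theta$-invariants and on the $\theta$-coinvariants of these tori.

\medskip
(1) Let $y$ be strongly regular, with $T_y$ anisotropic. By the previous
paragraph $T_y$ is a torus which lifts to $L_\scn$. Kneser's theorem gives
$H^1(F,L_\scn)=1$. So the $L(F)$-classes in the stable class of $y$ are
parametrized by the whole group $H^1(F,T_y)$. With compatible measures,
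$f^\Lef$ has the same orbital integral on all of them.

Write the semisimple element of the endoscopic datum as $x\hat\theta$, with $x$
in the standard torus $\wh T$ of $\wh L$. On the stable class of $y$, the
transfer factor varies by the character of $H^1(F,T_y)$ which corresponds,
under Tate--Nakayama duality, to the image $\bar x$ of $x$ in
$$\wh T_y=\wh T/(1-\hat\theta)\wh T;$$
see \cite[Theorem 5.1.D]{KS}. Since $T_y$ is anisotropic, the group of Galois
invariants of $\wh T_y$ is finite and is the dual of $H^1(F,T_y)$. So the
character is trivial only if $\bar x=1$. In that case $x\hat\theta$ is
conjugate to $\hat\theta$, and the datum is principal. In every other case the
sum defining the transfer is zero.

The same argument, with $\theta=1$, applies to the simply connected group
$H_0$.

\medskip
(2) For the principal datum we have $x=1$ and $\wh H_0=\wh L^{\hat\theta}$. All
restricted roots are of type $R_1$ in the sense of \cite[\S1.3]{KS}, and all
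come from $H_0$. Each of the factors $\Delta_I,\dots,\Delta_{IV}$ of
\cite[Ch.~4]{KS} is therefore $1$. So the transfer factor is a nonzero constant
on matching pairs.

Let $\gamma\in H_0(F)$ be strongly $\wt L$-regular, with anisotropic
centralizer $T_\gamma$. We claim that $\gamma$ matches an element
$y\in\wt L(F)$. By the isomorphism on coinvariants, $\gamma$ determines a
geometric conjugacy class $X\subset L_\scn\theta$, defined over $F$. It is a
homogeneous space of $L_\scn$. Its geometric stabilizer is a torus, whose
natural $F$-form $T'$ is isogenous to $T_\gamma$. Since $T'$ is anisotropic,
$H^2(F,T')=0$. Hence $X$ receives an equivariant $F$-morphism from a torsor
under $L_\scn$ \cite{Sp}. That torsor is trivial by Kneser's theorem, so $X(F)$
is nonempty. This proves the claim.

We must now compare the two stable orbital integrals
$$SO_y(f^\Lef)=\frac{|H^1(F,T_y)|}{\vol(T_y(F))},\qquad
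SO_\gamma(f^\EP)=\frac{|H^1(F,T_\gamma)|}{\vol(T_\gamma(F))}.$$
The map from invariants to coinvariants is an isogeny $T_y\to T_\gamma$. Its
kernel $D$ has order $4$, because $\theta$ interchanges two pairs of simple
roots. Up to a fixed constant, the Haar measures used in transfer are those for
which this isogeny preserves measure locally. Let $Y$ be the cokernel of
$T_y(F)\to T_\gamma(F)$. Then
$$\vol(T_\gamma(F))=\frac{|Y|}{|D(F)|}\vol(T_y(F)).$$
Since $H^2(F,T_y)=0$, there is an exact sequence
$$0\to Y\to H^1(F,D)\to H^1(F,T_y)\to H^1(F,T_\gamma)\to H^2(F,D)\to0.$$
Tate's Euler characteristic formula \cite[II.5.7]{Se} now gives
$$\frac{SO_\gamma(f^\EP)}{SO_y(f^\Lef)}
=\frac{|H^0(F,D)|\,|H^2(F,D)|}{|H^1(F,D)|}=|4|_F.$$
This ratio does not depend on $\gamma$.
\end{proof}

\end{document}
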